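\documentclass{article}
\usepackage{amsmath,amssymb}

\newcommand{\R}{{\bf R}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\Q}{{\bf Q}}
\newcommand{\om}{\omega}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{{\rm id}}
\newcommand{\Ham}{{\rm Ham}}
\newcommand{\Int}{{\rm Int}\,}
\newcommand{\hW}{{\widehat W}}
\newcommand{\hS}{{\widehat S}}
\newcommand{\proof}{\noindent{\bf Proof:\ }}
\newcommand{\QED}{\hfill$\Box$\medskip}
\newcommand{\step}[1]{\smallskip\noindent{\bf #1}\ }

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\title{From uniform convergence to spectral convergence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

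\begin{abstract}
We prove that the spectral norm is $C^0$-continuous on the Hamiltonian group of
every closed symplectic $4$-manifold with rational symplectic class. This
includes all projective surfaces, and no assumption is made on spheres. The
proof uses inflation to join a $C^0$-small Hamiltonian diffeomorphism to the
identity by a path that can be controlled along the skeleton of a Donaldson
polarization.
\end{abstract}

\section{Introduction}

Floer theory attaches to each Hamiltonian $H$ on a closed symplectic manifold
$(X,\om)$ a number $c(H)$, the action level at which the fundamental class
appears. The {\bf spectral norm} of $\phi\in\Ham(X)$ is
$$
\ga(\phi)=\inf\,\bigl(c(H)+c(\overline H)\bigr),
$$
where $H$ runs over the Hamiltonians that generate $\phi$ and $\overline H$
generates the inverse flow. The {\bf $C^0$-distance} is
$d(\phi,\psi)=\max_x d(\phi x,\psi x)$ for a fixed Riemannian metric. It is a
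basic open problem of $C^0$ symplectic topology to decide whether $\ga$ is
continuous with respect to $d$.

Continuity was proved by Viterbo~\cite{VIT} for $\R^{2n}$, by
Seyfaddini~\cite{SEY} for surfaces, by Buhovsky--Humili\`ere--Seyfaddini~\cite{BHS}
for symplectically aspherical manifolds, by Shelukhin~\cite{SH} for ${\bf C}P^n$
and by Kawamoto~\cite{KA} for negative monotone manifolds. For a general
rational manifold, Kawamoto showed that $c(H)+c(\overline H)$ is close to a
period of $\om$ when $\phi$ is $C^0$-small. What is missing is a choice of $H$
for which this period is zero. A $C^0$-small path from the identity to $\phi$
would give one, but the existence of such paths is itself open: see~\cite{AMW}.

In~\cite{DEF} McDuff, building on her work with Lalonde~\cite{LM}, used
inflation along symplectic surfaces to turn deformations of symplectic forms
into isotopies. Here we use that idea to construct a suitable $H$ in dimension
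$4$. Throughout, $X$ is connected, and it is called {\bf rational} if a positive
multiple of $[\om]$ is integral.

\begin{theorem}\label{main}
Let $(X,\om)$ be a closed rational symplectic $4$-manifold. For every $\eta>0$
there is $\eps>0$ such that $\ga(\phi)<\eta$ whenever $\phi\in\Ham(X)$ and
$d(\phi,\id)<\eps$.
\end{theorem}

To the best of our knowledge, this is the first result of its kind that makes no
hypothesis on the spheres in $X$. It applies, for instance, to all monotone del
Pezzo surfaces, and to blow-ups of arbitrary projective surfaces with rational
weights.

\begin{cor}
For $X$ as above, $\ga$ is uniformly continuous on $(\Ham(X),d)$. Hence it
extends continuously to the group of Hamiltonian homeomorphisms of $X$.
\end{cor}
\proof We have $|\ga(\phi)-\ga(\psi)|\le\ga(\phi\psi^{-1})$ and
$d(\phi\psi^{-1},\id)=d(\phi,\psi)$. \QED

When $X$ is monotone, the inequality of Kislev--Shelukhin~\cite{KS} then shows
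that Floer barcodes, taken up to shift, are $C^0$-continuous as well.
Theorem~\ref{main} will be deduced from the three propositions below.

\subsubsection*{Fine polarizations}

Let $Y\to F$ be a circle bundle over a closed surface, with a connection form
$\alpha$ of fiber integral $1$. Let $\si$ be a $2$-form on $F$ such that
$\si+\rho\,d\alpha$ is an area form for $0\le\rho<a$. Give $Y\times[0,a)$ the
form $\si+d(\rho\alpha)$ and collapse the circles in $\{\rho=0\}$. We call the
result a {\bf standard disc bundle}.

A {\bf polarization} of $X$ consists of a closed connected symplectic surface
$\Sigma$ of genus $\ge2$ and a primitive $\la$ of $\om$ on $W=X-\Sigma$, with the
following properties. First, $(W,\la)$ is the interior of a Liouville domain
whose completion $\hW$ is symplectomorphic to the completion of a Weinstein
domain. Second, if $Z^t$ is the Liouville flow and $K=\bigcap_{t>0}Z^{-t}(W)$ is
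the {\bf skeleton}, then $X-K$ is a standard disc bundle over $\Sigma$. The
polarization is {\bf $\de$-fine} if all Liouville trajectories in $W$ and all
fibers of $X-K$ have diameter $\le\de$.

\begin{prop}\label{fine}
A closed rational symplectic $4$-manifold contains a Lagrangian torus $L$ such
that, for each $\de>0$, there is a $\de$-fine polarization with $L\subset K$.
\end{prop}

Polarizations were introduced by Biran~\cite{BIR}, and they exist by the work of
Donaldson~\cite{DON} and Giroux~\cite{GIR}. The two extra properties are
extracted from Giroux's construction in \S5.

\subsubsection*{Maps near the skeleton}

Passing from $W$ to $\hW$ amounts to an infinite inflation along $\Sigma$. This
makes enough room to undo a $C^0$-small map near $K$. We write $\Ham_c$ for the
group generated by compactly supported Hamiltonians.

\begin{prop}\label{straight}
Fix a polarization of a closed rational symplectic $4$-manifold $X$. There is
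$\eps>0$ such that each $\phi\in\Ham(X)$ with $d(\phi,\id)<\eps$ maps $K$ into
$W$ and agrees near $K$ with an element $\Xi$ of $\Ham_c(\hW)$.
\end{prop}

The closest earlier work is that of Atallah--Mak--Wu~\cite{AMW}. They used
divisors and inflation to show that $C^0$-small symplectomorphisms of certain
rational surfaces are isotopic to the identity. The existence of an isotopy does
not by itself bound $\ga$, and the isotopy that produces $\Xi$ is not
$C^0$-small. The control appears when we remove the inflation by means of the
Liouville flow. For a fine polarization, the resulting path is small {\it on the
skeleton}, and the next result says that this is enough.

\begin{prop}\label{spec}
Let $L$ be a Lagrangian torus in a closed rational symplectic $4$-manifold $X$,
and let $\eta>0$. There is $\de>0$ such that every $\de$-fine polarization with
$L\subset K$ has the following properties.

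\noindent{\rm(i)} $\ga(\chi)\le2\eta$ for all $\chi\in\Ham_c(X-K)$.

\noindent{\rm(ii)} If $\theta_u$, $0\le u\le1$, is a Hamiltonian isotopy of $X$
with $\theta_0=\id$ and $d(\theta_ux,x)<\de$ for all $u$ and all $x\in K$, then
$\ga(\theta_1)\le4\eta$.
\end{prop}

\begin{remark}\rm
We do not settle the continuity problem for irrational classes or in dimensions
$\ge6$. Rationality is needed for polarizations to exist, and \S\S2--3 are
strictly $4$-dimensional.
\end{remark}

\section{Inflation in ruled surfaces}

Let $F$ be a closed connected surface of genus $\ge2$, and take $Y,\alpha,\si$ as
above, now with $\si+\rho\,d\alpha$ an area form for $0\le\rho\le a$. Collapsing
both ends of $Y\times[0,a]$ gives a sphere bundle $\pi:R\to F$ with symplectic
form $\om_R=\si+d(\rho\alpha)$ and sections $F_0=\{\rho=0\}$, $F_a=\{\rho=a\}$.
Let $B\subset F$ be a proper compact subsurface, possibly empty, and put
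$$
A=F_a\cup\pi^{-1}(B).
$$
Let $\Omega$ be the set of symplectic forms in the class $[\om_R]$ that are
positive on the fibers of $\pi$ and equal $\om_R$ near $A$.

We record two topological facts. Since $H^1_c(R-A)=0$, compactly supported
symplectic isotopies of $R-A$ are Hamiltonian. Also, $H^2(R,A)$ injects into
$H^2(R)$ when $B$ is empty, and it vanishes otherwise. Hence Moser's method,
applied to a family in $\Omega$, gives diffeomorphisms that are the identity near
$A$.

The next lemma is a relative form of the inflation argument of~\cite{LM,DEF}. We
inflate along $F_a$ and along the fibers at the same time, in the proportion that
preserves the ray of $[\om_R]$.

\begin{lemma}[Inflation]\label{infl}
Let $\om_t$, $0\le t\le1$, be a smooth family in $\Omega$ that equals $\om_R$ on a
fixed neighborhood of $A$. It can be deformed through such families to the
constant family $\om_R$. The deformation does not move those $\om_t$ that equal
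$\om_R$, and it preserves positivity on $F_0$.
\end{lemma}
\proof Suppose that $\om_t=\om_R$ on $\{\rho\ge b\}$, where $0<b<a$. Choose a
nondecreasing function $g(\rho)\le\rho$ that vanishes on $[0,b]$ and equals
$\rho$ near $a$. The form $\tau=\si+d(g(\rho)\alpha)$ is cohomologous to
$\om_R$. For $s\ge0$ let $G_s$ be the fiberwise diffeomorphism of $R$ given by
$\rho\mapsto(\rho+sg(\rho))/(1+s)$, and put
$$
I_s(\om)=(G_s)_*\,\frac{\om+s\tau}{1+s}.
$$
We have $(\om_R+s\tau)/(1+s)=G_s^*\om_R$. Hence $I_s(\om_R)=\om_R$, the forms
$I_s(\om_t)$ equal $\om_R$ near $A$, and $\om_t+s\tau$ is symplectic on
$\{\rho\ge b\}$. On $\{\rho\le b\}$ we have $\tau=\pi^*\si$, so that
$$
(\om+s\tau)^2=\om^2+2s\,\om\wedge\pi^*\si .
$$
The form $\om\wedge\pi^*\si$ is positive when $\om$ is positive on the fibers.
Thus $I_s(\om_t)\in\Omega$ for all $s\ge0$. For large $s$ the same formula shows
that $I_s((1-v)\om_t+v\om_R)\in\Omega$ for all $t,v\in[0,1]$. So we first
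increase $s$ and then increase $v$. \QED

Parts (i) and (ii) of the next result go back to Coffey~\cite{COF} and
Hind--Ivrii~\cite{HI}, and (iii) goes back to Gromov~\cite{GR} and
McDuff~\cite{RR}. We prove the relative versions that we need.

\begin{prop}\label{ruled}
{\rm(i)} A symplectomorphism of $R$ that is the identity near $A$ lies in
$\Ham_c(R-A)$.

\noindent{\rm(ii)} A closed connected symplectic surface $C\subset R-F_a$
homologous to $F_0$ is the image of $F_0$ under an element of $\Ham_c(R-F_a)$.

\noindent{\rm(iii)} Suppose that $B\ne\emptyset$. Let $M$ be a closed connected
symplectic $4$-manifold with the same Euler characteristic as $R$, and let $j$ be
a symplectic embedding of a neighborhood of $A$ into $M$. Then $j$ agrees near
$A$ with a symplectomorphism $R\to M$.
\end{prop}
\proof In (i) and (ii) put $M=R$ and $j=\id$, and in (ii) take $B=\emptyset$. Fix
a compatible almost complex structure $J_R$ for which $F_a$ and the fibers are
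holomorphic. Consider tame structures $J$ on $M$ that equal $j_*J_R$ near $j(A)$.

We use McDuff's structure theorem (\cite{RR}; see also \cite{WE}). For generic
such $J$, the $J$-spheres in the fiber class are the fibers of a Lefschetz
fibration on $M$, whose singular fibers are pairs of exceptional spheres. If
$M=R$, then $\pi_2(M)$ is generated by the fiber, and we get a smooth fibration
for every $J$, depending smoothly on $J$. The holomorphic curve $j(F_a)$ is a
section and identifies the base with $F$. In (iii) there are therefore no
singular fibers, since each would raise the Euler characteristic by one. So in
all cases we have a sphere bundle $\pi_J:M\to F$ with symplectic fibers, such
that $\pi_Jj=\pi$ on $F_a$ and near $\pi^{-1}(B)$.

We may arrange that $\pi_Jj=\pi$ near $F_a$ also. Let $r$ be the distance to
$F_a$, and interpolate along geodesics of $F$ from $\pi$ to $\pi_Jj$ with a
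weight $\beta(r)$. Here $\beta=0$ near $0$, $\beta=1$ for $r\ge\eps$, and
$r|\beta'|\le\eps$. The derivative of the new map is within $O(\eps)$ of the
value of $(1-\beta)d\pi+\beta\,d(\pi_Jj)$ at the nearest point of $F_a$. The
latter is a complex linear surjection. So for small $\eps$ the new map is a
fibration with symplectic fibers. This works for a compact family of $J$, and it
changes nothing where $\pi_Jj$ already equals $\pi$.

By Smale's theorem the group of compactly supported diffeomorphisms of an open
disc is contractible. Hence the diffeomorphisms $h:R\to M$ with $\pi_Jh=\pi$ and
$h=j$ near $A$ form a nonempty weakly contractible space. Each of them satisfies
$h^*\om_M\in\Omega$, because $H_2(R)$ is generated by $F_a$ and the fiber. Now
(iii) follows from Lemma~\ref{infl} and Moser's method.

For (i), call the map $\phi$ and join $J_R$ to $\phi_*J_R$ by a path $J_t$. We
get diffeomorphisms $h_t$ with $h_0=\id$ and $h_1=\phi$, and so a loop
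$h_t^*\om_R$ in $\Omega$ based at $\om_R$. Contract this loop by
Lemma~\ref{infl}. Moser's method gives $m_t$ with $m_0=m_1=\id$ such that
$h_tm_t$ is symplectic. This is a path from $\id$ to $\phi$ with compact support
in $R-A$.

For (ii), choose $J$ so that $C$ is holomorphic. Then $C$ is a section of
$\pi_J$, and we may take $h(F_0)=C$. Lemma~\ref{infl} gives a path $\om_t$ from
$h^*\om_R$ to $\om_R$ that is positive on $F_0$. Choose $m_t$ with $m_0=\id$ and
$m_t^*\om_t=\om_0$. The surfaces $hm_t^{-1}(F_0)$ are $\om_R$-symplectic and
start at $C$, and $hm_1^{-1}\in\Ham_c(R-F_a)$ by (i). An isotopy of closed
symplectic surfaces is induced by a symplectic isotopy supported near its
trace~\cite{AUR}, so (ii) follows. \QED

\section{Undoing a small map near the skeleton}

To prove Proposition~\ref{straight} we cut $\hW$ by a wall into two subcritical
halves. We first make $\phi$ respect the wall, and then treat each half
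separately. If $S$ is a compact Liouville surface, we write $\hS$ for its
completion and $S_t\subset\hS$ for the image of $S$ under the time $t$ Liouville
flow. Products always carry the product symplectic form.

The following decomposition is the Lefschetz version of the bisections of
Islambouli--Starkston~\cite{IS}.

\begin{lemma}\label{bisect}
The completion of a connected Weinstein $4$-domain is symplectomorphic to the
total space of a Lefschetz fibration $(x,y):E\to\R^2$, with connected fiber
$\hS$, such that:

\noindent{\rm(a)} $E$ contains $(\hS-S)\times\R^2$, and the projection is proper
on the complement;

\noindent{\rm(b)} outside two discs $D_-\subset\{x<-2\}$ and
$D_+\subset\{x>2\}$ the fibration is locally a symplectic product, with
transition maps supported in $S$;

\noindent{\rm(c)} each half $E_\pm=\{\pm x>0\}$ is symplectomorphic to a product
$\hS_\pm\times\R^2$, for some Liouville surface $S_\pm$.
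\end{lemma}
\proof The domain is obtained from a subcritical domain $W_0$ by attaching
$2$-handles along a Legendrian link. This link lies on a page $S$ of a supporting
open book of $\partial W_0$, which we may take to be a positive stabilization of
the open book with trivial monodromy (\cite{GICM,LV}; compare~\cite{AO}). So
$W_0$ has a Lefschetz fibration $(S;a_1,\dots,a_m)$, and the link consists of
disjoint curves $c_1,\dots,c_n$ in $S$. Thus the domain is Weinstein homotopic to
the total space of $(S;a_1,\dots,a_m,c_1,\dots,c_n)$: see~\cite{GP}.

Since the $c_j$ are Legendrian, Stokes' theorem shows that each component of
$S-\bigcup c_j$ meets $\partial S$. Hence there are disjoint proper arcs $b_j$
such that $b_j$ crosses $c_j$ once and misses the other $c_i$. In the total space
of $(S;c_1,\dots,c_n)$ the $2$-handle along $c_j$ then cancels the $1$-handle
with cocore $b_j\times D^2$. So this space, like $W_0$, is subcritical, and the
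completions of both are products with $\R^2$: see~\cite[Ch.~12, 14]{CE}.

Now take the standard model of the fibration~\cite[\S16]{SEI}, completed in both
fiber and base. Put the critical values of the $a_i$ in $D_-$, those of the $c_j$
in $D_+$, and all curvature over these discs. A half plane is symplectomorphic to
$\R^2$ by a map that is the identity near a given disc. So $E_-$ and $E_+$ are
the two subcritical completions. \QED

\begin{lemma}\label{flux}
Let $X$ be rational, and let $\phi\in\Ham(X)$ be sufficiently $C^0$-small. For
every loop $l$, the cylinder of short geodesics from $l$ to $\phi(l)$ has zero
area.
\end{lemma}
\proof Scale $\om$ to be integral. The area defines a class $v\in H^1(X;\R)$. It
is integral, since the cylinder traced by $l$ under a Hamiltonian isotopy has
zero area. So it suffices to see that $v$ is small, and we do this by the
argument of Benci and Sikorav~\cite{SIK}.

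Choose finitely many embedded loops that generate $H_1(X)$. Each is homotopic
into a Lagrangian torus $T$, namely its product with a small normal circle. The
torus $\phi(T)$ lies in a thin neighborhood $T\times\{|p|<\eps'\}$ in $T^*T$, and
has Liouville class $v|_T$. Its translate by $-v|_T$ is exact, and so meets the
zero section~\cite{GR}. Thus $|v|_T|<\eps'$. \QED

Identify $\hW$ with $E$. Let $P=\{x=0\}$ be the wall. By (b) it has the product
neighborhood $\hS\times(-2,2)\times\R$. Let $Q(t)\subset E$ be the compact set
that lies over $[-t,t]^2$ and has fiber $S_t$. Choose $r$ so that
$D_\pm\subset(1-r,r-1)^2$ and $K\subset\Int Q$, where $Q=Q(r)$.

We may compose the identification $\hW\to E$ with $Z^t$, since this preserves $K$
and only rescales $\om$. Therefore we may assume that $Q(r+6)\subset W\subset X$.
A $C^0$-small $\phi$ then defines a symplectic embedding $Q(r+5)\to E$.

\subsection*{Making $\phi$ respect the wall}

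\begin{lemma}\label{wall}
If $\phi\in\Ham(X)$ is sufficiently $C^0$-small, there is $\Psi\in\Ham_c(E)$ such
that $e=\Psi^{-1}\phi$ is the identity near $Q\cap P$ and maps $Q\cap E_\pm$ into
$E_\pm$.
\end{lemma}
\proof We make $\phi$ periodic in $x$ by pulling it back under an immersion, as
in Kirby's torus trick~\cite{KIR}. Write
$$
\Pi(t)=S_t\times\R\times[-t,t]\subset\hS\times\R^2 .
$$

\step{Step 1: An immersed disc bundle.} This step does not involve $\phi$. The
surface $S_{r+5}\times\{0\}\subset X$ extends to a symplectic immersion of a
closed surface $F$, in which the complement of $S_{r+5}$ is connected and has
genus $\ge2$. Indeed, there is a continuous extension for which this complement
has positive $\om$-area: take a mirror copy of $S_{r+5}$ and form its connected
sum with a surface of large area. Extend the area form of $S_{r+5}$ to $F$ with
the same total area. The derivative extends to a symplectic monomorphism
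$TF\to TX$, since $S^3$ is $2$-connected. Now apply Gromov's relative
$h$-principle, by which such formal data can be deformed to an isosymplectic
immersion in positive codimension (\cite[3.4.2]{PDR}, \cite[\S16.4]{EM}).

By the symplectic neighborhood theorem we get a symplectic immersion
$\iota:N\to X$ of a standard disc bundle over $F$, with zero section $F_0$. Over
$S_{r+4}$ it is the inclusion of $S_{r+4}\times D$, where $D\subset\R^2$ is a
small round disc. Choose action-angle coordinates
$$
(x,y):D-\{0\}\to(\R/\ell\Z)\times(-r-4,\,r+4),\qquad \ell<1,
$$
with $y\to-r-4$ at the center. Then $y$ is an affine function of $\rho$, and so
is defined on all of $N$.

Any two area preserving embeddings of a closed rectangle into an open disc are
Hamiltonian isotopic. Hence, after composing $\iota$ with a Hamiltonian
diffeomorphism supported in $S_{r+5}\times(-1,1)\times(-r-4,r+4)$, we may assume
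that in these coordinates $\iota$ is the identity on
$S_{r+4}\times[-\ell/4,\ell/4]\times[-r-3,r+3]$.

\step{Step 2: Straightening the zero section.} If $\phi$ is small enough, it
lifts to a symplectic embedding $\tilde\phi$ of $N'=\{y\le r+3\}$ into $N$. This
lift satisfies $\iota\tilde\phi=\phi\iota$ and is $C^0$-close to the inclusion.
In particular $\tilde\phi(F_0)$ lies in $N_0=\{y<-r-3\}$. We will compose
$\tilde\phi$ with elements of $\Ham_c(N_0)$ to get an embedding $\phi'$ that is
the identity near $F_0$. Note that $\phi'=\tilde\phi$ on $\{y\ge-r-2\}$.

By Proposition~\ref{ruled}(ii) we can arrange that $\phi'(F_0)=F_0$. The induced
area preserving map of $F_0$ is homotopic to the identity, and has zero flux by
Lemma~\ref{flux}. So it is Hamiltonian, and we can make it the identity.

The normal derivative of $\phi'$ is now a gauge transformation, with a homotopy
class $v\in H^1(F;\Z)$. It acts on $\pi_1(N-F_0)$ by $l\mapsto l\,m^{v(l)}$,
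where the meridian $m$ is central and of infinite order. This automorphism is
inner, because $\phi'$ is close to the inclusion on $\partial N'$. Since
$\pi_1(F)$ has trivial center, it follows that $v=0$. So we can remove the normal
derivative by fiberwise quadratic Hamiltonians. A symplectic germ whose $1$-jet
along $F_0$ is the identity extends to an element of $\Ham_c(N_0)$, as one sees
by cutting off its generating function. This gives the desired $\phi'$.

\step{Step 3: Passing to a product.} Let $\tilde F\to F$ be the covering with
group $\pi_1(S_{r+4})$. It consists of $S_{r+4}$ with half cylinders attached.
Lift $\phi'$ to the pullback bundle by means of its homotopy to the inclusion.
The lift is close to the inclusion on $\{y\ge-r-2\}$. It is the identity near the
zero section, again because $\pi_1(F)$ has trivial center. It maps
$S_{r+2}\times\{y\le r+2\}$ into the part of the bundle over a compact surface
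$S'$ that is obtained from $S_{r+4}$ by adding collars.

Over $S'$ write the form as $\si+d(\rho(d\vartheta+\beta))$, where $\beta$ is a
$1$-form on $S'$ that vanishes on $S_{r+4}$. Attach half cylinders to $S'$.
Extend $\beta$ with compact support, and extend $\si$ so that each end has
infinite area and all the forms $\si+\rho\,d\beta$ remain positive. The resulting
surface is symplectomorphic to $\hS$ relative to $S_{r+4}$. Apply Moser's method
to the symplectic forms $\si+d(\rho(d\vartheta+t\beta))$. The Moser vector field
is dual to $\rho\beta$, so it preserves $\rho$ and vanishes over $S_{r+4}$. In
this way we obtain a symplectic embedding
$$
\phi'':S_{r+2}\times\{y\le r+2\}\to\hS\times D .
$$
It is the identity near $S_{r+2}\times\{0\}$, it sends no other point to
$\hS\times\{0\}$, and it equals $\tilde\phi$ on $\{y\ge-r-2\}$.

\step{Step 4: Inflating along the zero section.} Remove $\hS\times\{0\}$ and
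insert the infinite region $\{y\le-r-4\}$. Extending $\phi''$ by the identity, we
get an embedding of $S_{r+2}\times(\R/\ell\Z)\times(-\infty,r+2]$ into
$\hS\times(\R/\ell\Z)\times\R$. It is exact, since it is the identity on a
deformation retract of its domain. Its conjugates by translations in $y$ form a
path of exact embeddings of $\Pi(r+2)/\ell\Z$ that joins the inclusion to
$\tilde\phi$. This path is induced by a compactly supported Hamiltonian isotopy.

Lift the isotopy to $\hS\times\R^2$, and let $\Phi$ be its endpoint. On
$\Pi(r+2)$ the map $\Phi$ is close to a deck translation. After following the
isotopy by the flow of a cutoff of the function $y$, we may assume that this
translation is trivial. Then
$$
\Phi=\phi\ \mbox{ on }\ \Pi(r+2)\cap\{|x|\le\ell/5\},\qquad
\Phi(\Pi(r+2))\supset\Pi(r+1),
$$
where the inclusion holds by a degree argument.

\step{Step 5: Returning to $E$.} The lifted Hamiltonian is periodic in $x$, so
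trajectories that start in $\{|x|\le1\}$ stay in a bounded range of $x$. Cutting
off the Hamiltonian beyond this range, we get $\Phi'\in\Ham_c(\hS\times\R^2)$
with $\Phi'=\Phi$ on $\{|x|\le1\}$. Choose a diffeomorphism $\nu:\R\to(-1,1)$
with $0<\nu'\le1$ and $\nu(x)=x$ for $|x|\le1/2$. The map
$$
\kappa(z,x,y)=\bigl(z,\nu(x),y/\nu'(x)\bigr)
$$
is a symplectomorphism onto $\hS\times(-1,1)\times\R\subset E$. Let
$\Psi=\kappa\Phi'\kappa^{-1}$, extended by the identity.

Then $\Psi=\phi$ near $Q\cap P$ and on $P\cap\Pi(r+2)$. The rest of $P$ is sent
by $\Phi$ into the complement of $\Pi(r+1)$, and $\kappa$ maps this complement
into itself. On the other hand $\phi(Q)\cap\{|x|<1\}\subset\Pi(r+1)$. As $\phi$
is injective, we conclude that
$$
\Psi(P)\cap\phi(Q)=\phi(P\cap Q).
$$
So $e$ maps $Q-P$ into $E-P$. Each set $Q\cap E_\pm$ is connected and contains
points fixed by $e$, and the lemma follows. \QED

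\subsection*{Extending over each half}

The next lemma is related to the Eliashberg--Polterovich theorem on local
Lagrangian knots~\cite{ELP}. We prove it by cutting out the image of $e$ and
filling the hole with a product.

\begin{lemma}\label{half}
For $e$ as in Lemma~\ref{wall}, there are $\Phi_\pm\in\Ham_c(E_\pm)$ that equal
$e$ on $Q\cap E_\pm$.
\end{lemma}
\proof We treat $V=E_-\cup P$, the other half being the same. Put $Q_0=Q\cap V$
and $Q_1=Q(r-1)\cap V$. Let $O=V\cap\Int Q(r')$, with $r'>r$ so close to $r$ that
$e$ maps $O-P$ into $E_-$ and is the identity near $O\cap P$. Denote the
corresponding subsets of the trivial fibration $\hS\times\R^2$ by
$V^\flat,Q_0^\flat,Q_1^\flat,O^\flat$.

The complement of $[1-r,r-1]^2$ in the half plane is simply connected. So by (a)
and (b) there is a symplectomorphism $g:V^\flat-Q_1^\flat\to V-Q_1$ that covers
the identity of the base and is the identity on $\hS-S$. Define
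$$
M=\bigl(V-e(Q_1)\bigr)\cup O^\flat ,
$$
where $O^\flat-Q_1^\flat$ is glued in by $eg$. Let $j$ be the inclusion on
$O^\flat$, and let $j=g$ near $\partial V^\flat-Q_1^\flat$ and outside a large
compact set. These definitions agree on overlaps, since $e=\id$ near $O\cap P$.
Use $j$ to attach $T=\hS\times\{x\ge0\}$ to $M$. We get a connected symplectic
manifold $M^+$, and $j$ extends to an embedding, defined near $T\cup Q_0^\flat$
and near infinity, which identifies $M^+$ with $\hS\times\R^2$ outside compact
sets. The Euler characteristic of $M^+$ is that of $S$, because $V$ and $Q_0$
have the same Euler characteristic.

Choose $t$ and a disc $D'$ so large that $\Int(S_t\times D')$ contains the
compact set in question. This open set has the form $R-A$, where $R$ is a product
and $B\ne\emptyset$. Close up the corresponding part of $M^+$ in the same way.
Proposition~\ref{ruled}(iii) gives a symplectomorphism $G:\hS\times\R^2\to M^+$
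that equals $j$ outside a compact set.

We now correct $G$ near $C=T\cup Q_0^\flat$. The translations $\tau_t$ in the
positive $x$-direction map $C$ into itself. The embeddings
$\tau_{-t}G^{-1}j\,\tau_t$ of neighborhoods of $C$ are the identity outside
compact sets, and they equal the inclusion for large $t$. Moreover $H^1_c(C)=0$,
since the $\tau_t$ push $C$ properly to infinity. Hence $G^{-1}j$ agrees near $C$
with an element of $\Ham_c(\hS\times\R^2)$. Composing $G$ with this element, we
may assume that $G=j$ near $C$ also.

It follows that $G$ maps $V^\flat-Q_0^\flat$ onto $V-e(Q_0)$. Define $\Phi_-$ to
be $e$ on $Q_0$ and $Gg^{-1}$ on $V-Q_0$. This is a symplectomorphism with
compact support in $E_-$. By (c) its support lies in an open set symplectomorphic
to some $R-A$. Hence $\Phi_-\in\Ham_c(E_-)$ by Proposition~\ref{ruled}(i). \QED

\subsection*{Proof of Proposition~\ref{straight}}

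The map $\Xi=\Psi\Phi_-\Phi_+$ lies in $\Ham_c(\hW)$, and it equals $\phi$ on
$Q$, which is a neighborhood of $K$. \QED

\section{Spectral estimates}

We use rational coefficients and do not normalize Hamiltonians. Two Hamiltonians
are identified if their flows are homotopic with fixed endpoints and their means
agree. The classes form a group, and we denote a class by the same letter as its
time-one map. We need the following standard properties of $c$, on $X$ and on
$X\times X$ (see \cite{SCH,OH,FOOO}, and \cite[\S5]{EP} for the last).

\smallskip\noindent
(S1) $c$ is conjugation invariant, $c(\id)=0$, and $c(vw)\le c(v)+c(w)$.

\noindent
(S2) $c(H)-c(G)\le\int_0^1\max(H_t-G_t)\,dt$.

\noindent
(S3) $c(w)$ lies in the action spectrum of $w$, which is nowhere dense.

\noindent
(S4) $c(v\times w)=c(v)+c(w)$.
\smallskip

\noindent
For a class $w$ put $\tilde\ga(w)=c(w)+c(w^{-1})$. This is at most the Hofer
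length of any Hamiltonian in the class. By (S1), inserting a factor $v$ anywhere
in a product raises $c$ by at most $c(v)$.

\begin{lemma}\label{mono}
Let $w_u=\xi_uw_0$, $0\le u\le1$, where $\xi_u$ is the flow of a Hamiltonian
$F_u$. If $F_u\le0$ at every fixed point of $w_u$, for all $u$, then
$c(w_1)\le c(w_0)$.
\end{lemma}
\proof Fix $u$ and $\beta>0$. There is a function $F'\ge F_u-\beta$ that vanishes
near the fixed set of $w_u$. Let $\zeta^t$ be its flow. For small $t>0$, (S2)
gives $c(w_{u+t})\le c(\zeta^tw_u)+2\beta t$. Also, $\zeta^tw_u$ has the same
fixed points and the same action spectrum as $w_u$. So $c(\zeta^tw_u)=c(w_u)$ by
(S3) and continuity. Thus the upper right derivative of the continuous function
$c(w_u)$ is everywhere $\le0$. \QED

Fix a polarization. Call a function $h\ge0$ {\bf radial} if it has compact
support in the disc bundle $X-K$ and depends only on $\rho$. Its flow rotates the
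fibers. So if the polarization is $\de$-fine, this flow moves points by at most
$\de$, however large $h$ may be.

\begin{lemma}\label{radial}
Given $L$ and $\eta$, there is $\de>0$ such that $c(h)\le\eta$ for every radial
function $h$ of every $\de$-fine polarization with $L\subset K$.
\end{lemma}
\proof We construct maps of Hofer length $\le\eta$ that move all points by a
definite amount, except for points arbitrarily close to $L$.

Let $(q,p)$ be cotangent coordinates near $L=\{p=0\}$. Choose a Morse function
$f$ on $X$ whose critical points lie on $L$. We may assume that on disjoint balls
of radius $3r$ about these points, with the origin of $q$ at the center, $f$ is
the sum of a function of $q$ and a form $b(p)=\frac12(\pm p_1^2\pm p_2^2)$. Write
$f=f_1+f_2$, where $f_2=b(p)$ on these balls. Let $\psi_0$ be the time $t$ map of
$f_2$ followed by that of $f_1$. For small $t>0$ it has Hofer length $<\eta/2$,
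both flows move points much less than $r$, and all fixed points lie in the open
balls of radius $r$.

For $s>0$ put $m=(|p|^2+s^2)^{1/2}$ and $b_s=b/m$. Let $\kappa_s$ be the time-one
map of $\eps\beta b_s$, where $\beta$ is a cutoff function supported in the balls
of radius $3r$ and equal to $1$ on those of radius $2r$. The functions
$\beta b_s$ are $C^1$-bounded uniformly in $s$. So we can fix $\eps>0$ such that,
for all $s$, the map $\psi_s=\psi_0\kappa_s$ has Hofer length $\le\eta$ and moves
points outside the $r$-balls by at least some $\de_0>0$. For small $\eps$ it
changes the coordinate $q$ of a point in an $r$-ball by
$\pm(t\nabla b+\eps\nabla b_s)$. Now $|\nabla b|=|p|$ and
$$
\langle\nabla b,\nabla b_s\rangle=\frac{|p|^2}{m}-\frac{2b^2}{m^3}\ge
\frac{|p|^2}{2m}.
$$
Hence this change has length $\ge\eps/3$ when $|p|\ge s$. We conclude that there
is $\de>0$, independent of $s$, such that $d(\psi_sx,x)\le\de$ only if $x$ lies
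in the neighborhood $\{|p|<s\}$ of $L$.

Given $h$, choose $s$ so that $h$ vanishes on this neighborhood. Let $\zeta^u$ be
the flow of $h$. A fixed point $x$ of $\zeta^u\psi_s$ has $d(\psi_sx,x)\le\de$,
and so $h(x)=0$. Lemma~\ref{mono} gives $c(\zeta^1\psi_s)\le c(\psi_s)$.
Therefore $c(h)\le\tilde\ga(\psi_s)\le\eta$. \QED

\subsection*{Proof of Proposition~\ref{spec}}

If $H$ has compact support in $X-K$, then $H$ and $\overline H$ are both bounded
above by a radial function. So (i) follows from Lemma~\ref{radial} and (S2).

For (ii) we use the shift by a Morse flow from~\cite{SEY} and the local exchange
of factors from~\cite{BHS}. Those arguments need control on all of $X$. To do
without it, we subtract a large radial function, in the spirit of the spectral
killers of~\cite{KILL}.

The exchange $(x,x')\mapsto(x',x)$ is a unitary map in a product of Darboux
charts. Hence there are a small open ball $U\subset X$ and a Hamiltonian map $\si$
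of $X\times X$, of Hofer length $\le\eta$, that equals the exchange on
$U\times U$. Let $\psi$ be the time-one map of a $C^2$-small Morse function on
$X\times X$, of Hofer length $\le\eta$, all of whose fixed points lie in
$U\times U$. Let $C\ge1$ be a Lipschitz constant for $\si$. Choose $\de$ as in
Lemma~\ref{radial}, and also so small that whenever $d(\psi^{-1}p,p)\le4C\de$,
the closed $4C\de$-ball about $p$ lies in $U\times U$.

Let $G_u$ generate $\theta_u$. There is a neighborhood $V=K\cup\{\rho>\rho_0\}$
of $K$ whose points are moved less than $\de$ by every $\theta_u$. Choose a
radial $h$ with $h\ge2\max|G|$ on $X-V$, and let $k_u$ be the flow of $-h$. It
preserves $V$. Put
$$
a_u=\theta_uk_u,\qquad b_u=k_u\theta_u^{-1},\qquad
w_u=\psi\,(\id\times b_u)\,\si\,(a_u\times\id)\,\si^{-1}.
$$
We claim that Lemma~\ref{mono} applies to $w_u$. Let $p$ be a fixed point, and
write
$$
\si^{-1}p=(x,x'),\qquad\si(a_ux,x')=(y',y),\qquad z=\theta_u^{-1}y .
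$$
By the composition formula, the value at $p$ of the Hamiltonian of the path is
$$
F_u(p)=G_u(a_ux)-G_u(y)-h(x)-h(z).
$$
If $x\notin V$ or $z\notin V$, this is $\le0$ by the choice of $h$. Otherwise
$d(a_ux,x)\le2\de$ and $d(b_uy,y)\le2\de$. Then both $(y',y)$ and
$\psi^{-1}p=(y',b_uy)$ are within $4C\de$ of $p$. Hence $(y',y)\in U\times U$,
where $\si^{-1}$ is the exchange. So $y=a_ux$, the first two terms cancel, and
again $F_u(p)\le0$.

Thus $c(w_1)\le c(\psi)$. By (S4) and (S1),
$$
c(a_1)+c(b_1)=c(a_1\times b_1)\le c(w_1)+c(\psi^{-1})+\tilde\ga(\si)
\le\tilde\ga(\psi)+\tilde\ga(\si)\le2\eta .
$$
Finally $\theta_1=a_1k_1^{-1}$ and $\theta_1^{-1}=k_1^{-1}b_1$, while
$c(k_1^{-1})=c(h)\le\eta$. Hence $\ga(\theta_1)\le4\eta$. \QED

\section{Fine polarizations and the main theorem}

\subsection*{Proof of Proposition~\ref{fine}}

Scale $\om$ to be integral, and let $L$ be a product of two circles of rational
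area in a Darboux ball. After scaling again, a Hermitian line bundle ${\cal L}$
with curvature $-2\pi i\om$ has trivial holonomy on $L$. In cotangent coordinates
near $L$ we then have $\om=dp\wedge dq$ and $\nabla=d-2\pi i\,p\,dq$. Choose a
compatible $J$ for which $p+iq$ is holomorphic near $L$. Norms and distances in
this proof are taken in the metric $g_k=k\,\om(\cdot,J\cdot)$.

The section $e^{-\pi k|p|^2}$ of ${\cal L}^k$ is holomorphic near $L$. Cutting it
off at a fixed value of $|p|$, we get asymptotically holomorphic sections
$\tau_k$ concentrated along $L$, as in~\cite{AGM}. Write $\nabla',\nabla''$ for
the complex linear and antilinear parts of $\nabla$. We apply the perturbation
theorem of Donaldson and Auroux~\cite{DON,AUR}, followed by the construction in
the proof of~\cite[Theorem~2]{GIR}. For any $\eps_0>0$ and all large $k$, these
give sections $s_k$ with the following properties.

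\smallskip\noindent
(1) $|s_k-\tau_k|_{C^1}\le\eps_0$, and $s_k$ vanishes transversely along a
symplectic surface $\Sigma$.

\noindent
(2) $|\nabla''s_k|\le\frac12|\nabla's_k|$ everywhere.

\noindent
(3) There are $c_1,r>0$, independent of $k$, such that $|\nabla's_k|\ge c_1$
outside a family of balls of radius $r$ whose centers are at least $4r$ apart.

\noindent
(4) Write the connection on ${\cal L}^k$ as $d-2\pi ik\la_k$ in the
trivialization $s_k/|s_k|$. Then $(X-\Sigma,\la_k)$ is the interior of a
Weinstein domain. Its boundary is the normal circle bundle of $\Sigma$, on which
$k\la_k$ is a connection form.
\smallskip

\noindent
To see (3), recall how Giroux proceeds. He first makes $\nabla's_k$ uniformly
transverse to zero, keeping uniform bounds on its derivatives. By the inverse
function theorem its zeros are then uniformly separated, and it is uniformly
bounded below outside balls of any fixed radius about them. He then changes $s_k$
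only inside such balls, whose radius may be taken arbitrarily small.

Let $s=\beta\tau_k+(1-\beta)s_k$, where $\beta$ is a fixed function of
$\sqrt k|p|$ that equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. On
$\{\sqrt k|p|\le2\}$ we have $\nabla''\tau_k=0$, and $|\tau_k|$ has a positive
lower bound independent of $k$. So does $|\nabla'\tau_k|$ on
$\{1\le\sqrt k|p|\le2\}$. Hence, if $\eps_0$ is small, $s$ has the same zero set
as $s_k$ and satisfies (2). It also satisfies (3), with a smaller $c_1$, outside
the tube $\{\sqrt k|p|\le1\}$.

Let $\la$ be the primitive of $\om$ defined by $s$. Since $s/s_k$ is close to
$1$, the form $\la-\la_k$ is the differential of a compactly supported function.
Thus $\la$ and $\la_k$ have the same completion. In the tube $\la=p\,dq$, so $L$
lies in the skeleton $K$ of $\la$. By (4), the Liouville flow identifies $X-K$
with a standard disc bundle~\cite{BIR,GIR}. The fiber over a point of $\Sigma$
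consists of that point and the trajectories that converge to it. The surface
$\Sigma$ is connected by (4), and has genus $\ge2$ for large $k$ by the
adjunction formula.

It remains to bound the trajectories. Put $v=-d\log|s|$, and let $v'$ be the
$1$-form $2\pi k\,\la\circ J$, which is metrically dual to a positive multiple of
the Liouville field. Up to a common constant factor, $|\nabla's|=|s||v+v'|$ and
$|\nabla''s|=|s||v-v'|$. So (2) gives
$$
\langle v,v'\rangle\ge\tfrac3{16}|v+v'|^2,\qquad |v'|\le\tfrac34|v+v'| .
$$
It follows that $|s|$ decreases along trajectories, at a rate per unit length of
at least a fixed multiple of $|\nabla's|$. Since $|s|$ is bounded, the part of a
trajectory outside the balls and the tube has length bounded independently of
$k$. The balls are uniformly separated, so the trajectory meets a bounded number
of them. Inside the tube it is radial, and it never reenters the tube. Thus all
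trajectories, and hence all fibers, have bounded $g_k$-diameter. In the fixed
metric their diameters are $O(k^{-1/2})$. \QED

\subsection*{Proof of Theorem~\ref{main}}

Let $L$ be as in Proposition~\ref{fine}. Given $\eta$, take $\de$ from
Proposition~\ref{spec}, and choose a $\de/4$-fine polarization with $L\subset K$.
Let $\eps<\de/4$ be as in Proposition~\ref{straight}. Suppose that
$\phi\in\Ham(X)$ and $d(\phi,\id)<\eps$, and choose $\Xi\in\Ham_c(\hW)$ that
agrees with $\phi$ near $K$.

We now remove the inflation. Put $\Xi_u=Z^{-u}\,\Xi\,Z^u$ for $u\ge0$. If $H$ is
a compactly supported Hamiltonian that generates $\Xi$, then $e^{-u}H\circ Z^u$
generates $\Xi_u$. For some large $u=s$ this function is supported in $W$ and has
Hofer length $\le\eta$. So we may regard $\Xi_s$ as an element of $\Ham(X)$, and
$$
\ga(\Xi_s)\le\eta .
$$

The path $u\mapsto\Xi_u$ is Hamiltonian because $H^1_c(\hW)=0$. Moreover
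$\Xi_u(K)=Z^{-u}\phi(K)$ lies in $W$. Cutting off the generating Hamiltonian near
these sets, we get a Hamiltonian isotopy $\psi_u$, $0\le u\le s$, of $X$ such
that $\psi_0=\id$ and $\psi_u\phi=\Xi_u$ near $K$. On $K$ we have
$$
\phi^{-1}\psi_u\phi=\phi^{-1}Z^{-u}\phi\,Z^u,
$$
and this map moves points by at most $2\eps+\de/2<\de$.
Proposition~\ref{spec}(ii) and conjugation invariance give
$\ga(\psi_s)\le4\eta$.

Finally, $\chi=\Xi_s^{-1}\psi_s\phi$ is the identity near $K$. So it has compact
support in the standard disc bundle $X-K$, and therefore in an open set of the
form $R-F_a$. By Proposition~\ref{ruled}(i) it lies in $\Ham_c(X-K)$, and
Proposition~\ref{spec}(i) gives $\ga(\chi)\le2\eta$. Since
$\phi=\psi_s^{-1}\Xi_s\chi$, we obtain $\ga(\phi)\le7\eta$. As $\eta$ was
arbitrary, this proves the theorem. \QED

\end{document}
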